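\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cK}{\mathcal K}\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}\newcommand{\pt}{\mathrm{pt}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\im}{im}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[subsection]{Definition}
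\theoremstyle{remark}\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\title{The Hodge standard inequality over a $p$-adic base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the inequality of the Hodge standard conjecture for cohomologically primitive classes supported on the closed fibre of an arbitrary projective scheme over a $p$-adic ring of integers, with coefficients in an arbitrary polarized motive. Equality holds only for numerically trivial classes. When the scheme is a point, this turns the congruence modulo $4$ of Ancona and Marmora into the exact signature, without complex multiplication. When it is regular and flat, this is Zariski's lemma in higher codimension, with no assumption on the reduction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Grothendieck's standard conjecture of Hodge type \cite{Gro} prescribes the sign of the self-intersection of a primitive algebraic cycle. Ancona and Marmora \cite{AM} consider a polarized CM motive in mixed characteristic with supersingular reduction. They prove that the form induced on the algebraic classes of the special fibre has negative index divisible by $4$, and they conjecture that it is positive definite for every polarized motive. We prove a positivity theorem for all projective schemes over a $p$-adic ring of integers, of which this conjecture is the case of a point.

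Over a field of characteristic $p$, Grothendieck's conjecture was proved for abelian fourfolds \cite{Anc}, squares of K3 surfaces \cite{IIK} and powers of abelian threefolds \cite{Agu}. Milne \cite{Mil02} reduced the case of all abelian varieties to the Hodge conjecture for CM abelian varieties, which is the subject of the recent preprint \cite{OAI}; see \cite{Mil26}. None of these results is used here.

Gillet and Soul\'e \cite{GS} extended the conjecture to regular arithmetic schemes. For divisors contained in a closed fibre, the inequality they predict is Zariski's lemma. In higher codimension K\"unnemann \cite{Kun}, building on \cite{BGS}, obtained it when the fibre is strictly semistable and its strata satisfy the standard conjectures. We remove both assumptions.

Let $\OO$ be the ring of integers of a $p$-adic field and $\FF$ its residue field.

\begin{definition}
Let $X$ be a regular projective $\OO$-scheme of pure dimension $d$, with an ample class $L$. A $\QQ$-cycle $Z$ of codimension $n\le d/2$ is \emph{vertical} if it is supported on the closed fibre. It is \emph{primitive} if $L^{d-2n+1}\cdot Z$ has class zero in the $\ell$-adic cohomology of the geometric closed fibre.
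\end{definition}

\begin{theorem}\label{introA}
Every primitive vertical cycle $Z$ satisfies
\[(-1)^n\,Z\cdot Z\cdot L^{d-2n}\ \ge\ 0.\]
Equality holds if and only if $Z\cdot Z'=0$ for all vertical cycles $Z'$ of codimension $d-n$.
\end{theorem}

Flatness is not assumed, so smooth varieties over $\FF$ are included. Regularity serves only to intersect cycles, and it can be dropped if one works with Chern characters. This gives our main result; the definitions are in \S\ref{vertical} and the precise statement is Theorem \ref{main}.

\begin{theorem}\label{introB}
Theorem \ref{introA} holds for vertical classes on any projective $\OO$-scheme of pure dimension, with coefficients in any motive $(M,q)$ over $\OO$ such that the Betti realization of $q$ is a polarization. In particular, taking $X=\Spec\FF$, the form $q$ is positive definite on the algebraic classes of $M_\FF$ modulo numerical equivalence.
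\end{theorem}

The proof has two parts. The first concerns smooth varieties over $\overline\FF$. A primitive cycle of the wrong sign would produce two ample classes whose ratio has an imaginary quadratic eigenvalue. On a $\PP^1$-bundle over a high power of the variety, this contradicts the hard Lefschetz theorem. Cramer's rule extends the resulting inequality to the inverses of the Lefschetz operators. We obtain a Weil cohomology with complex coefficients which satisfies the Hodge--Riemann relations.

The second part passes to an arbitrary $X$. On a semistable alteration, the self-intersection is expressed through the Green operator of a finite dimensional Laplacian. However, $L$ is only nef there, and for nef classes the inequality is false: if $E$ is the exceptional divisor of the blow-up of a point in a fourfold, then $L\cdot E^2=0$ and $E^4=-1$. We therefore perturb $L$ to an ample class $L+\eps A$ and prove two estimates. Classes coming from $X$ are asymptotically primitive as $\eps\to0$ (Proposition \ref{chern}), and the Green operator does not amplify the error (Proposition \ref{strict}).

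\begin{remark}
Two parts of the standard conjectures are not proved here. We do not show that a numerically trivial primitive class vanishes in $\ell$-adic cohomology. Also, cycles that are primitive only modulo numerical equivalence are treated only for varieties satisfying the Lefschetz standard conjecture (Corollary \ref{corB}).
\end{remark}

\subsection*{Organisation of the paper}
Section \ref{conv} fixes notation, and Section \ref{statements} contains the main theorem and its consequences. Sections \ref{frac}--\ref{arch} carry out the first part of the proof. Section \ref{nef} studies nef classes and Section \ref{sst} semistable schemes. The proof is completed in Section \ref{end}.

\section{Conventions}\label{conv}

\subsection{Varieties}
We fix $k=\overline\FF$, a prime $\ell\neq p$ and a complex embedding of $\OO$. A \emph{variety} is a smooth projective $k$-scheme of pure dimension. It is \emph{polarized} if it comes with a rational ample class, denoted $L$. Products carry the sum of the polarizations. We write $H(W)$ for the total $\ell$-adic cohomology, with Tate twists trivialized. Algebraic classes have rational coefficients. The K\"unneth projectors are algebraic \cite{KM}. Hence permuting the factors of a tensor product of cohomology groups, without signs, preserves algebraic classes.

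\subsection{Lefschetz modules}
A \emph{Lefschetz module} is a finite dimensional graded vector space $V$ with an operator $L$ of degree $2$ such that $L^i\colon V^{-i}\to V^i$ is bijective for $i\ge0$. We call the degree the \emph{weight}. Then $V$ is a representation of $\mathrm{SL}_2$, with lowering operator $\Lambda$. A vector $x\in V^{-m}$ is \emph{primitive} if $L^{m+1}x=0$. Put $L^{[j]}=L^j/j!$. The Weyl element $w\in \mathrm{SL}_2$ satisfies $w^{-1}Lw=-\Lambda$ and, for $x$ primitive of weight $-m$,
\[w(L^{[j]}x)=(-1)^jL^{[m-j]}x .\]

For a polarized variety, $H(W)$ is a Lefschetz module with $H^i$ in weight $i-\dim W$ \cite[4.1.1]{De80}. For $x\in H^i$ put
\[b(x,y)=(-1)^{i(i-1)/2}\int_W x\cdot wy .\]
This form is nondegenerate and $(-1)^i$-symmetric on $H^i$, and the Lefschetz decomposition is orthogonal. For $x$ primitive of weight $-m$ we have $b(L^{[j]}x,L^{[j]}x)=\binom mj b(x,x)$. Since $w$ is compatible with tensor products and the Koszul signs cancel,
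\begin{equation}\label{mult}
b(x\otimes x',y\otimes y')=b(x,y)\,b(x',y').
\end{equation}

\subsection{Motives}
A motive over $\OO$ is a triple $M=(\cW,e,s)$. Here $\cW$ is smooth and projective over $\OO$, of pure relative dimension, $e$ is a projector modulo homological equivalence, and $s$ is a Tate twist. We put $H(M)=eH(\cW_k)$. A \emph{polarized motive} is a motive with a map $q\colon\Sym^2M\to\one$ whose Betti realization is a polarization. Then $H(M)\subset H^{2s}(\cW_k)$. The sign convention is that $q$ is positive on real classes of type $(0,0)$.

\subsection{Vertical classes}\label{vertical}
Let $X$ be a projective $\OO$-scheme of pure dimension $d$, with closed fibre $Y$ and ample class $L$. A bounded complex $\mathcal F$ of vector bundles on $X\times_\OO\cW$, exact off the closed fibre, has localized Chern characters $\ch_j(\mathcal F)$. These are bivariant classes \cite[\S18.1, \S20.1]{Ful}. A \emph{vertical class of degree $n$ with coefficients in $M$} is a $\QQ$-linear combination $\alpha$ of classes $\ch_{n+s}(\mathcal F)$.

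Such a class determines a cycle $\alpha\cap[X\times\cW]$ on the closed fibre, and an ordinary Chern character there. Applying $1\otimes e$ to their $\ell$-adic classes gives
\[[\alpha]\in H_*(Y_k)\otimes H(M),\qquad \cl(\alpha)\in H^*(Y_k)\otimes H(M).\]
Let $c\colon M\otimes M'\to\one$ be a morphism and $\beta$ a vertical class of degree $d-n-j$ with coefficients in $M'$. Pairing $[\alpha]$ with $L^j\cl(\beta)$ by means of $c$ gives a number $c(\alpha,L^j\beta)$. It is rational, being the degree of a zero-cycle on $Y\times\cW\times\cW'$. We call $\alpha$ \emph{numerically trivial} if all these numbers vanish. For $2n\le d$, we call it \emph{primitive} if $L^{d-2n+1}\cl(\alpha)=0$.

\section{Main statements}\label{statements}

\begin{theorem}\label{main}
Let $(M,q)$ be a polarized motive over $\OO$. Let $X$ be a projective $\OO$-scheme of pure dimension $d$, with an ample class $L$. Let $\alpha$ be a primitive vertical class on $X$ of degree $n\le d/2$ with coefficients in $M$. Then
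\[(-1)^n\,q(\alpha,L^{d-2n}\alpha)\ \ge\ 0,\]
with equality if and only if $\alpha$ is numerically trivial.
\end{theorem}

The proof is given in Section \ref{end}. We first draw its consequences.

\begin{proof}[Proof of Theorem \ref{introA}]
Take $M=\one$. Let $Z$ be an integral vertical subscheme of codimension $n$. Since $X$ is regular, $\OO_Z$ has a finite locally free resolution. The cycle $\ch_n(\OO_Z)\cap[X]$ is supported on $Z$, and the Koszul complex at the generic point shows that it equals $[Z]$. So vertical cycles are vertical classes, and \S\ref{vertical} gives their usual cohomology classes and intersection numbers.
\end{proof}

\begin{cor}[{\cite[Conjecture 3.1]{AM}}]\label{corA}
For every polarized motive $(M,q)$ over $\OO$, the form induced by $q$ on $\mathrm{Hom}(\one,M_\FF)$ modulo numerical equivalence is positive definite.
\end{cor}

\begin{proof}
Take $X=\Spec\FF$ and $n=0$. Every cycle on $\cW_\FF$ is a Chern character, and primitivity is automatic.
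\end{proof}

\begin{cor}\label{corB}
Let $X$ be a smooth projective geometrically connected $\FF$-scheme of dimension $d$ which satisfies the Lefschetz standard conjecture. Let $L$ be ample and $2n\le d$. Then $(-1)^nZ\cdot Z\cdot L^{d-2n}$ is positive definite on the numerical classes of codimension $n$ killed by $L^{d-2n+1}$.
\end{cor}

\begin{proof}
Put $m=d-2n$ and suppose that $L^{m+1}Z$ is numerically trivial. After enlarging $\FF$, there is a correspondence $\theta$ inverting $L^{m+2}$ on $H^{2n-2}$. The cycle $Z-L\theta L^{m+1}Z$ is primitive and numerically equivalent to $Z$. Apply Theorem \ref{introA} to it.
\end{proof}

\begin{remark}
Corollary \ref{corB} applies to all products of curves, surfaces, abelian varieties and complete intersections \cite{Kle}. Thus the conclusion $4\mid s_-$ of \cite[Theorems 1.4 and 1.5]{AM} becomes $s_-=0$. The hypotheses of complex multiplication, of supersingularity and of liftability of $L$ are not needed.
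\end{remark}

\section{Fractional classes}\label{frac}

The inverses of the Lefschetz operators are not known to be algebraic. Andr\'e adjoined them to the algebraic classes in his theory of motivated cycles \cite{And}. We show that they become algebraic after clearing a denominator.

\begin{definition}
A \emph{denominator} is a homogeneous algebraic class $\delta$ on a connected polarized variety such that $L\delta=0$ and $b(\delta,\delta)\in\QQ_{>0}$. An even class $x\in H(W)$ is \emph{fractional} if $x\otimes\delta$ is algebraic for some denominator $\delta$.
\end{definition}

By \eqref{mult}, a tensor product of denominators is a denominator. Hence the fractional classes form graded $\QQ$-algebras $\cA(W)$. These contain the algebraic classes and are stable under pull-back and push-forward. We put $R=\cA(\Spec k)\subset\QQ_\ell$.

\begin{lemma}\label{cramer}
On a polarized variety $W$, the operators $\Lambda$ and $w$ and the projectors of the Lefschetz decomposition are fractional correspondences.
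\end{lemma}

\begin{proof}
We may assume $W$ connected, of dimension $d$. These operators are polynomials in $L$, the K\"unneth projectors and the inverses of the Lefschetz isomorphisms \cite[\S1.4]{Kle}. So it suffices to treat the inverses.

Fix a parity. Let $U$ be the sum of the $H^j$ of that parity with $j\geq d$, and let $U'$ be the sum of the corresponding $H^{2d-j}$. We may assume $U\ne0$. Choose Poincar\'e dual bases $u_1,\dots,u_r$ and $u'_1,\dots,u'_r$. The projector onto $U$ has the algebraic class $\iota=\sum u'_i\otimes u_i$. The Lefschetz isomorphism $U'\to U$ has an algebraic class $\beta=\sum\beta_{ij}u_i\otimes u_j$. Put
\[\omega=\sum_{\pi\in\mathfrak S_r}\operatorname{sgn}(\pi)\,u_{\pi1}\otimes\dots\otimes u_{\pi r},\qquad \delta=\det(\beta_{ij})\,\omega\otimes\omega .\]
Antisymmetrize $\beta^{\otimes r}$ and $\iota\otimes\iota\otimes\beta^{\otimes(r-1)}$ in two groups of $r$ factors $U$. By Cramer's rule we obtain nonzero rational multiples of
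\[\delta\qquad\text{and}\qquad\Bigl(\sum(\beta^{-1})_{ji}\,u'_i\otimes u'_j\Bigr)\otimes\delta .\]
So both classes are algebraic. Up to sign and transposition, the bracket is the class of the inverse Lefschetz isomorphism.

It remains to see that $\delta$ is a denominator on $W^{2r}$. The operator $L$ preserves $U$ and is nilpotent, so it kills $\omega$ and $\delta$. By \eqref{mult},
\[b(\delta,\delta)=\bigl(r!\,\det(\beta_{ij})\det(b(u_i,u_j))\bigr)^2 .\]
Up to sign, the product of the two determinants is the determinant of $w\colon U\to U'$ followed by the Lefschetz isomorphism. This map acts by a nonzero rational number on each piece of the Lefschetz decomposition.
\end{proof}

\section{From hard Lefschetz to positivity}\label{positivity}

The aim of this section is Theorem \ref{character}. The idea of obtaining a sign from hard Lefschetz on a projective bundle, by solving a linear equation for a rational parameter, goes back to Bloch and Gieseker \cite{BG}.

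\begin{lemma}\label{imaginary}
Let $Z$ be a variety of dimension $2n+1$ with rational ample classes $A$ and $B$. Let $v\in H^{2n}(Z)\otimes\overline\QQ_\ell$ be nonzero, with $A^2v=0$ and $Bv=\lambda Av$. Then $\QQ(\lambda)$ is not an imaginary quadratic field.
\end{lemma}

\begin{proof}
Suppose it is, and embed it in $\CC$. The sector $\Omega=\RR_{>0}+\RR_{>0}\lambda$ is open. Choose $\mu\in\Omega$ and $N$ such that $\zeta\mu\in\Omega$, where $\zeta=e^{2\pi i/(N+1)}$. Consider the homogeneous polynomial with rational coefficients
\[f(\mu_1,\dots,\mu_N,\nu_1,\dots,\nu_N)=\int_0^1\prod_{j}\bigl((1-t)\mu_j+t\nu_j\bigr)\,dt .\]
For $\mu_j=\mu$ and $\nu_j=\nu$ its value is $(\nu^{N+1}-\mu^{N+1})/((N+1)(\nu-\mu))$, which has a simple zero along $\nu=\zeta\mu$. By symmetry, $\partial f/\partial\mu_1\neq0$ there. As $f$ is affine in $\mu_1$, we can move the other variables slightly into $\QQ(\lambda)$ and solve for $\mu_1$. This gives a zero of $f$ with all coordinates in $\Omega\cap\QQ(\lambda)=\QQ_{>0}+\QQ_{>0}\lambda$.

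After scaling, there are therefore ample line bundles $A_j,B_j$ in the span of $A$ and $B$ with $A_jv=\mu_jAv$ and $B_jv=\nu_jAv$. On $Z^N$ put $\mathbf A=\boxtimes A_j$ and $\mathbf B=\boxtimes B_j$. The tautological class $\xi$ of $\PP(\mathbf A\oplus\mathbf B)$ is ample, and $(\xi-\mathbf A)(\xi-\mathbf B)=0$. Every quadratic monomial in $A,B$ kills $v$. So every monomial of degree $N+1$ in $\mathbf A,\mathbf B$ kills $v^{\otimes N}$, and
\[\xi^{N+1}v^{\otimes N}=\xi\sum_{i=0}^N\mathbf A^i\mathbf B^{N-i}v^{\otimes N}=(N+1)!\,f\cdot\xi\,(Av)^{\otimes N}=0 .\]
But $v^{\otimes N}$ is nonzero of weight $-(N+1)$ on this bundle. This contradicts hard Lefschetz.
\end{proof}

On $(\PP^1)^{2n}$, polarized by the sum of the point classes $h_i$ of the factors, put $\eta_n=\prod_{j=1}^n(h_{2j-1}-h_{2j})$. Then $L\eta_n=0$ and $\eta_n^2=(-2)^n\pt$. So $\eta_n$ is a denominator.

\begin{prop}\label{key}
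Let $z$ be the class of a cycle of dimension $n\ge1$ on a connected polarized variety $W$, with $Lz=0$. Put $t=b(z,z)$.
\begin{enumerate}
\item The number $t$ is not a negative rational number.
\item There are $C,C'\in\QQ_{>0}$ and a fractional class $y$ on a polarized variety such that $b(y,y)=C'(Ct-t^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $z\neq0$. Let $d=\dim W$ and $\kappa=\int_WL^{[d]}$. Write $z=L^{[d-2n]}x$ with $x\in H^{2n}$ primitive, so that $t=(-1)^n\int xz$. On $W\times(\PP^1)^{2n}$ consider
\[v_1=x\otimes1,\qquad v_2=1\otimes\eta_n,\qquad \varphi=(-1)^nz\otimes\eta_n .\]
The class $\varphi$ is algebraic of codimension $d$, and $L\varphi=0$. We compute
\begin{equation}\label{coupling}
\begin{aligned}
L^{[d]}v_1&=z\otimes\pt,& L^{[d]}v_2&=\kappa\,\pt\otimes\eta_n,\\
\varphi v_1&=(t/\kappa)\,L^{[d]}v_2,&\qquad \varphi v_2&=2^nL^{[d]}v_1 .
\end{aligned}
\end{equation}
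In particular $L^{d+1}$ and $\varphi^2$ kill every $v$ in the span of $v_1,v_2$.

There is a vector bundle $E$ of rank $r>d$ with $\ch E=r+N\varphi$, for some $N>0$. Indeed, write $N\varphi=\ch E_1-\ch E_2$ and embed $E_2$ as a subbundle of $\OO(jL)^{r}$, with quotient $E_3$. Since $L\varphi=0$, the bundle $E=(E_1\oplus E_3)(-jL)$ works.

On $\PP(E)$ the tautological class satisfies $\xi^rv=c_0\,\xi^{r-d}\varphi v$ with $c_0\in\QQ^\times$. Hence $\xi^iL^jv$ vanishes if $j>d$, if $i\geq r$ and $j\ge1$, or if $i\ge r+d$. Let $A$ be an ample class obtained by adding a large multiple of $L$ to $\xi$, and put $h=r+d-1$. Then, for some $c_1,c_2\in\QQ_{>0}$,
\begin{equation}\label{powers}
A^{h+1}v=0,\quad A^{h-1}Lv=c_1\xi^{r-1}L^{[d]}v,\quad A^hv=\xi^{r-1}(c_2L^{[d]}+c_0\varphi)v .
\end{equation}
Let $Z\subset\PP(E)$ be a smooth intersection of $h-1$ very ample divisors proportional to $A$. It has dimension $2n+1$. By weak Lefschetz, its Gysin map is injective in degrees $>2n+1$. Thus $A^2v=0$ on $Z$.

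(1) Suppose $t\in\QQ_{<0}$. By \eqref{coupling} there is $v\ne0$, with coefficients in $\overline\QQ_\ell$, such that $\varphi v=\mu L^{[d]}v$ and $\mu^2=2^nt/\kappa<0$. By \eqref{powers}, $v$ is nonzero on $Z$ and satisfies $c_1Av=(c_2+c_0\mu)Lv$ there. This contradicts Lemma \ref{imaginary} for $B=A+L$.

(2) By \eqref{coupling} and \eqref{powers}, the Gram matrix of $v_1,v_2$ for the form $b$ of $(Z,A)$ is a positive rational multiple of
\[\begin{pmatrix}c_2t&2^nc_0t\\2^nc_0t&2^n\kappa c_2\end{pmatrix}.\]
Take $y=\kappa c_2v_1-c_0tv_2$, which is fractional by Lemma \ref{cramer}. The value of this matrix on $y$ is $\kappa^2c_2^3t-2^n\kappa c_2c_0^2t^2$.
\end{proof}

\begin{theorem}\label{character}
There is a ring homomorphism $\tau\colon R\to\RR$ such that $\tau(b(x,x))\ge0$ for every fractional class $x$ on every polarized variety.
\end{theorem}

\begin{proof}
Let $T\subset R$ be the set of finite sums of numbers $b(x,x)$ with $x$ fractional. It contains the squares of $R$ and is stable under sums and products.

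For $z$ as in Proposition \ref{key}, put $\nu(z)=b(z,z)/b(\pt,\pt)$. Here $b(\pt,\pt)=1/\kappa$ is a positive rational number. We claim that every $t\in T$ is of the form $\nu(z)$. By the Lefschetz decomposition, $t$ is a positive rational combination of numbers $b(z_j,z_j)$, with $z_j$ homogeneous, fractional and killed by $L$, on connected varieties. After tensoring with denominators, including suitable $\eta_i$, the $z_j$ are algebraic of one dimension $n\ge1$. Positive rational numbers are sums of squares, so after repeating and rescaling the $z_j$ we have $t=\sum\nu(z_j)$. On the product of the varieties, take
\[z=\sum_j\pt\otimes\dots\otimes z_j\otimes\dots\otimes\pt .\]
Its terms are orthogonal and killed by $L$, so $\nu(z)=t$.

By Proposition \ref{key}(1), $-1\notin T$. Hence there is a homomorphism $\tau_0$ from $R$ to an ordered field which is nonnegative on $T$ \cite[\S4.3]{BCR}. By Proposition \ref{key}(2), every element of $\tau_0(T)$ is bounded by a rational number. This applies to squares, so every element of $\tau_0(R)$ is bounded in absolute value. Let $\tau$ be the standard part of $\tau_0$.
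\end{proof}

\section{An archimedean cohomology}\label{arch}

We now turn Theorem \ref{character} into Hodge--Riemann relations on a whole cohomology theory. A theory of this kind is predicted in \cite[Conjecture 9.5]{Sch}. On Lefschetz motives one is constructed in \cite{Agu}.

\begin{theorem}\label{Hinfty}
There is a Weil cohomology $H_\infty$ on varieties, with complex coefficients, which has the following properties.
\begin{enumerate}
\item Fractional correspondences act on $H_\infty$, compatibly with composition and tensor products. In particular, identities between them which hold in $\ell$-adic cohomology hold in $H_\infty$.
\item There is an antilinear ring automorphism $\sigma$ of $H_\infty(W)$ which is compatible with tensor products, commutes with fractional correspondences and fixes algebraic classes.
\item For $x\in H^i_\infty(W)$ put $S(x,y)=(-1)^{i(i-1)/2}\int_W x\cdot\sigma y$. Every real ample class satisfies hard Lefschetz, and $\langle x,y\rangle=S(x,wy)$ is a positive definite hermitian form.
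\end{enumerate}
\end{theorem}

\begin{proof}
We use the theorem of Doplicher and Roberts \cite[Theorem 6.1]{DR} in the following form. Let $\mathcal C$ be a small $\CC$-linear symmetric monoidal category with finite dimensional spaces of morphisms and $\End(\one)=\CC$. Suppose that it has an antilinear monoidal involution $\dagger$, unitary constraints and orthogonal direct sums, and that $f^\dagger f\neq0$ for $f\ne0$. Suppose also that for each object $V$ there is $r\colon\one\to\overline V\otimes V$ such that, with $\overline r$ the flip of $r$, both $(\overline r^\dagger\otimes1)(1\otimes r)$ and $(r^\dagger\otimes1)(1\otimes\overline r)$ are identities. Then $\mathcal C$, completed under subobjects, is a category of unitary representations of a compact group. In particular it has a symmetric monoidal $\dagger$-functor to finite dimensional Hilbert spaces.

Start with the category whose objects are disjoint unions of polarized varieties and whose morphisms are the fractional correspondences $H(W)\to H(W')$, of all degrees. Use the flip without signs as symmetry. Let $f^\dagger$ be the adjoint of $f$ for $b$. It is fractional by Lemma \ref{cramer}. By \eqref{mult}, $\dagger$ is monoidal and the flip is unitary. A computation on decomposable tensors gives $\tr(f^\dagger g)=b(f,g)$, where on the right $f$ and $g$ are classes on $W\times W'$.

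Extend scalars along $\tau\colon R\to\CC$. By Theorem \ref{character}, the hermitian form $\tau\tr(f^\dagger g)$ is positive semidefinite. Its rank is finite, since large Gram determinants vanish already in $\QQ_\ell$. Its radical is the tensor ideal of negligible morphisms. Let $\mathcal C$ be the quotient by this ideal. View $b$ as a morphism $W\otimes W\to\one$. Then $(b\otimes1)(1\otimes b^\dagger)=(-1)^i$ on $H^i$, and the flip multiplies $b$ by the same sign. So we may take $\overline W=W$ and $r=b^\dagger$, and the theorem applies.

Let $H_\infty(W)$ be the Hilbert space attached to $W$, graded by the K\"unneth projectors. The identity correspondence shows that the underlying vector space does not depend on $L$. Cup products, traces and cycle classes are morphisms of $\mathcal C$, and the axioms of a Weil cohomology are identities between these morphisms. This proves (1).

Define $\sigma$ by $\langle x,y\rangle=b(x,\sigma y)$. A fractional correspondence has the same adjoint for both forms, so it commutes with $\sigma$. In particular $\sigma$ is independent of $L$. Both forms are multiplicative, and $\sigma$ is complex conjugation on the point. This proves (2), and also (3) for rational classes.

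For real classes we argue by induction on the dimension, as in \cite{McM}. Write $L=\sum t_jD_j$ with $t_j>0$ and $D_j$ smooth very ample divisors. Let $x$ have weight $-m<0$, with $L^mx=0$. Each $x|_{D_j}$ is primitive, and $S(x,L^mx)=(m-1)!\sum t_j\|x|_{D_j}\|^2$. So $D_jx=0$, and $x=0$ by hard Lefschetz for $D_j$. Thus $L$ satisfies hard Lefschetz, and positivity follows by continuity.
\end{proof}

\begin{prop}\label{betti}
Let $(M,q)$ be a polarized motive over $\OO$. Then $q(x,\sigma y)$ is a positive definite hermitian form on $H_\infty(M)=eH_\infty(\cW_k)$.
\end{prop}

\begin{proof}
Fix a relatively ample class on $\cW$. In each cohomology theory, define an endomorphism $u$ of $H^{2s}$ by $q(ex,ey)=b(ux,y)$. It is self-adjoint for $b$, and on the special fibre it is fractional.

In Betti cohomology $b$ and $q$ are polarizations. So $u$ is positive semidefinite for the Hodge metric, and $\ker u=\ker e$. Let $\chi\in\QQ[T]$ be the minimal polynomial of $u$ on its image. Its roots are positive, and $u\chi(u)=e\chi(u)=0$. By comparison and smooth proper base change these identities hold in $H(\cW_k)$. Hence they hold in $H_\infty(\cW_k)$.

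There $u$ commutes with $\sigma$, so it is hermitian with nonnegative spectrum. For $x=ex$ we get $q(x,\sigma x)=\langle ux,x\rangle\ge0$. If this number is zero, then $ux=0$ and $0=e\chi(u)x=\chi(0)x$.
\end{proof}

\section{Nef classes and the perverse filtration}\label{nef}

\begin{definition}
A \emph{polarized module} is a finite dimensional complex vector space with commuting Lefschetz structures $L_1,\dots,L_r$, that is, an action of $\mathrm{SL}_2^r$, together with a sesquilinear form $S$. We require that $S$ pairs opposite multiweights and that each $L_i$ is skew for $S$. We also require that $\langle x,y\rangle=S(x,wy)$ is hermitian and positive definite, where $w$ is the product of the Weyl elements.
\end{definition}

In such a module $S$ is invariant under $\mathrm{SL}_2(\RR)^r$. So $w$ is unitary and $|S(x,y)|\le\|x\|\,\|y\|$.

Let $W$ be a variety with a nef class $L$ and an ample class $A$. For $\eps>0$, the space $V=H_\infty(W)$ is a polarized module for $L_\eps=L+\eps A$. We write $\|\cdot\|_\eps$ for its norm. The monodromy filtration of $L$ and the \emph{perverse filtration} are
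\[F^j=\sum_{i\geq \max(0,-j)}\ker L^{i+1}\cap\im L^{i+j},\qquad P_jV^i=F^{i-j}V^i .\]
Any map commuting with $L$ preserves $F$. We have $LP_j\subset P_j$ and $AP_j\subset P_{j+2}$. The orthogonal of $P_j$ for $S$ is $P_{-j-1}$. We give $\Gr^P_jV^i$ the $L$-weight $i-j$ and the $A$-weight $j$.

\begin{theorem}[Cattani--Kaplan]\label{CK}\leavevmode
\begin{enumerate}
\item If $L+D$ and $L-D$ are nef, then $DP_j\subset P_j$.
\item The map $A^j\colon\Gr^P_{-j}V\to\Gr^P_jV$ is bijective for $j\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard $V$ as a real vector space with the form $\operatorname{Re}S$. On the part of each parity, the grading is a split mixed Hodge structure of Hodge--Tate type, polarized by every real ample class. So $L+D$, $L-D$ and $A$ are the logarithms of monodromy of a nilpotent orbit \cite[(4.66)]{CKS}. By \cite[Theorem 3.3]{CK}, the monodromy filtration is constant on each open face of their cone. Moreover, the filtration of the whole cone is the monodromy filtration relative to that of any face. The first assertion shows that $3L+D$ has the same filtration as $L$, which gives (1). The second, with $D=0$, is (2).
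\end{proof}

The next limit argument is in the spirit of \cite{dCM}.

\begin{lemma}\label{norms}
The space $\Gr^PV$, with $L$, $A$ and the form induced by $S$, is a polarized module. For $x\in P_j$ we have $\|x\|_\eps=O(\eps^{-j/2})$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Identify $V$ with $\Gr^PV$ by a graded splitting, and let $g_\eps$ act by $\eps^{j/2}$ on $\Gr^P_j$. Then $g_\eps^{-1}L_\eps g_\eps$ tends to $\Gr L+\Gr A$, which satisfies hard Lefschetz by Theorem \ref{CK}(2). Likewise $S(g_\eps\cdot,g_\eps\cdot)$ tends to the nondegenerate form $\Gr S$. The Weyl element depends continuously on the Lefschetz operator. So $\langle g_\eps x,g_\eps y\rangle_\eps$ tends to $\Gr S(x,wy)$. This limit is nondegenerate and semidefinite, hence definite. The estimate follows from the convergence.
\end{proof}

We call $a\in V$ \emph{moderate} if $A^ja\in P_j$ for all $j\ge0$. This property distinguishes the classes that come from a scheme on which $L$ is ample.

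\begin{prop}\label{chern}
Let $g\colon W\to Y$ be a morphism to a projective $k$-scheme, and let $L$ be the pull-back of an ample class. Let $W'$ be a variety and $\alpha$ a polynomial in Chern classes of vector bundles on $Y\times W'$. Then the coordinates of $g^*\alpha\in V\otimes H_\infty(W')$, in any basis of $H_\infty(W')$, are moderate.
\end{prop}

\begin{proof}
Add an ample class of $W'$ to $L$. The perverse filtration of $W\times W'$ is then $P\otimes H_\infty(W')$. Theorem \ref{CK}(2) shows that $\Gr_i^P$ vanishes in cohomological degrees $<2i$, so the class $A^j$ lies in $P_j$. Replacing $W$ and $Y$ by their products with $W'$, it therefore suffices to prove the following: for a vector bundle $E$ on $Y$, the Chern classes of $g^*E$ preserve $P$.

We may assume that $E$ has constant rank $r$. Since $L$ preserves $P$, we may twist $E$ and assume that the tautological class $\xi$ of $\PP(E)$ is very ample. Fix $N>\dim Y$. Containing a given curve imposes more than $N$ conditions on a member of $|N\xi|$. Hence $r-1$ general members cut out a subscheme $T$ which is finite over $Y$. Then $L$ is ample on $T$, and so is $L\pm\xi/C$ for large $C$.

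The scheme $T\times_YW$ is finite over $W$ and is cut out by $r-1$ equations in $\PP(g^*E)$. So it has pure dimension $\dim W$ and class $(N\xi)^{r-1}$. Choose smooth projective alterations $T_i$ of its components \cite[Theorem 4.1]{dJ}, with maps $\pi_i\colon T_i\to W$. By the projection formula, the $j$-th Segre class of $g^*E$ acts as a rational combination of the operators $\pi_{i*}\,\xi^j\,\pi_i^*$. The maps $\pi_i^*$ and $\pi_{i*}$ commute with $L$ and preserve weights, so they preserve $P$. So does $\xi$, by Theorem \ref{CK}(1) on $T_i$. Finally, the Chern classes are polynomials in the Segre classes.
\end{proof}

\begin{prop}\label{smoothcase}
Let $m\ge0$, and let $a\in V^{-m}$ be moderate with $L^{m+1}a=0$. Then $S(a,L^ma)\ge0$. If equality holds, then $S(a,P_0)=0$.
\end{prop}

\begin{proof}
The class $\bar a\in\Gr^P_0V$ is killed by $A$ and by $L^{m+1}$. By Lemma \ref{norms}, $S(a,L^ma)=m!\,\|\bar a\|^2$. If this is zero, then $a\in P_{-1}$.
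\end{proof}

\section{Semistable degenerations}\label{sst}

This section proves the analogue of Proposition \ref{smoothcase} for a semistable scheme. We begin with the lemma of Deligne and Saito \cite[\S4.2]{Sai}, \cite{GNA}.

\begin{lemma}\label{kahler}
Let $\partial$ be an endomorphism of a polarized module which is skew for $S$, commutes with all $L_i$ and has square zero. Suppose that it has degree $1$ for two of the gradings and degree $0$ for the others. Then $\Delta=\partial\partial^\dagger+\partial^\dagger\partial$ commutes with $\mathrm{SL}_2^r$, and $\ker\partial/\im\partial$ is a polarized module.
\end{lemma}

\begin{proof}
The operator $\partial$ is a highest weight vector. If nonzero, it generates a representation $\mathcal D\cong\CC^2\otimes\CC^2$, which contains $\partial^\dagger=-w^{-1}\partial w$. The anticommutator is an equivariant map on
\[\Sym^2\mathcal D=(\Sym^2\CC^2\otimes\Sym^2\CC^2)\oplus\CC .\]
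It kills the first summand, because $\partial^2=0$. So all anticommutators of elements of $\mathcal D$ are invariant, and in particular $\Delta$ is. The cohomology is identified with the submodule $\ker\Delta$.
\end{proof}

\subsection{The weight complex}\label{complex}
Let $X'$ be a projective strictly semistable scheme of dimension $d$ over a complete discrete valuation ring with residue field $k$. Let $L$ be a nef class and $A$ an ample class on $X'$. Let $D_i$ be the components of the closed fibre, and put $D_I=\bigcap_{i\in I}D_i$. In the exterior algebra on symbols $e_i$, let $\iota_i$ be the contraction dual to $e_i$. For $r\ge1$ put
\[C_r=\bigoplus_{|I|=r}H_\infty(D_I)\,e_I,\qquad \rho=\sum_i\rho_i\,e_i\wedge,\qquad \gamma=\sum_i\gamma_i\,\iota_i .\]
Here $\rho_i$ is restriction to the intersection with $D_i$, $\gamma_i$ is the corresponding Gysin map, and $\gamma C_1=0$. Then $\rho^2=\gamma^2=0$. On $C_r$ with $r\ge2$, the operator $\rho\gamma+\gamma\rho$ is multiplication by $\sum[D_i]=0$. The projection formula gives
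\[S(\rho x,y)=S(x,\gamma y),\qquad S(\gamma x,y)=-S(x,\rho y).\]

The following is the first page of Steenbrink's weight spectral sequence \cite{Ste}:
\[\cK=\bigoplus_{r\ge1}C_r[u]/(u^r),\qquad\partial=\gamma+u\rho .\]
The relations above show that $\partial$ is well defined and that $\partial^2=0$. Keep the weights of the spaces $H_\infty(D_I)$, and give $u^iC_r$ the $u$-weight $2i-r+1$. For $x,y\in C_r$, put $S(u^ix,u^jy)=(-1)^iS(x,y)$ if $i+j=r-1$, and $0$ otherwise. By Theorem \ref{Hinfty}, $\cK$ is a polarized module for $(u,L_\eps)$. The differential $\partial$ is skew, has degree $(1,1)$, and commutes with $u$, $L$ and $A$. The filtrations $F$ and $P$ and Lemma \ref{norms} extend to $\cK$ summand by summand.

\begin{prop}\label{strict}
For all $j$ we have $P_j\cap\partial\cK\subset\partial P_j$.
\end{prop}

\begin{proof}
We use Deligne's degeneration argument \cite{De68}. Since $\partial$ commutes with $L$, it preserves $F$. Consider the spectral sequence of $(\cK,\partial,F)$. The operators $u,L,A$ act on it and commute with its differentials $\partial_r$. These are skew for the forms induced by $S$. For the $u$-, $L$- and $A$-weights, $\partial_r$ has degree $(1,r,1-r)$.

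The page $E_0$ is a polarized module by Lemma \ref{norms}. Lemma \ref{kahler} applies to $\partial_0$ and then to $\partial_1$, so $E_2$ is a polarized module. An endomorphism of negative degree of a Lefschetz module which commutes with the Lefschetz operator is zero. Applying this to $A$ gives $\partial_r=0$ for all $r\ge2$. This means that $F^i\cap\partial\cK\subset\partial F^{i-1}$ for all $i$. As $\partial$ raises the weight by one, this is the assertion.
\end{proof}

When $L$ is ample, the next computation is K\"unnemann's \cite{Kun}, transposed to $H_\infty$.

\begin{prop}\label{flatcase}
Let $m\ge0$, let $\phi\in C_1$ have weight $-m-1$, and put $a=-\gamma\rho\phi$. Suppose that $a$ is moderate and that $L^{m+1}a=0$. Then $-S(\phi,L^ma)\ge0$. If equality holds, then $S(\phi,a')=0$ for all $a'\in P_0\cap\gamma\rho C_1$.
\end{prop}

\begin{proof}
Let $\Lambda_u$ and $\Lambda$ be the lowering operators of $u$ and $L_\eps$. Put $\partial'=[\Lambda_u,\partial]$. This operator is skew and independent of $\eps$. The proof of Lemma \ref{kahler} gives
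\[\partial'^2=0,\qquad\partial\partial'=-\partial'\partial,\qquad\partial^\dagger=-[\Lambda,\partial'] .\]
On $C_1$ we have $\partial=u\rho$ and $\partial'=\rho$, so $\partial\partial'=\gamma\rho$ there.

Let $G$ be the Green operator, which is zero on $\ker\Delta$ and inverts $\Delta$ on the orthogonal complement. It depends on $\eps$, and it commutes with $\mathrm{SL}_2^2$, $\partial$ and $\partial'$. Since $G\partial^\dagger\partial$ is an orthogonal projector,
\begin{equation}\label{green}
\|G^{1/2}\partial\zeta\|_\eps\le\|\zeta\|_\eps\qquad(\zeta\in\cK).
\end{equation}

The class $a=-\partial\partial'\phi$ is exact and is killed by $\partial$ and $\partial'$. Hence $\partial\partial'\Lambda Ga=\partial\partial^\dagger Ga=a$. So $\partial\partial'$ kills $\phi+\Lambda Ga$, and this element is orthogonal for $S$ to $\partial\partial'\cK$. Put $y=G^{1/2}a$. We obtain
\begin{equation}\label{formula}
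-S(\phi,a')=S(\Lambda y,G^{1/2}a')\qquad(a'\in\gamma\rho C_1).
\end{equation}

We next estimate $L_\eps^{m+1}y$. For $1\le j\le m+1$, the class $L^{m+1-j}A^ja$ is exact and lies in $P_j$. By Proposition \ref{strict} it equals $\partial\zeta_j$ for some $\zeta_j\in P_j$. Since $L^{m+1}a=0$, \eqref{green} and Lemma \ref{norms} give
\[\|L_\eps^{m+1}y\|_\eps\le\sum_{j\ge1}\binom{m+1}{j}\eps^j\|\zeta_j\|_\eps=O(\eps^{1/2}).\]
The vector $y$ has weight $1-m$. Write $y=\sum_jL_\eps^jy_j$, with $y_j$ primitive of weight $1-m-2j$. For $j\ge2$ we have $m+1+j\le m-1+2j$. So the norm of $L_\eps^{m+1+j}y_j$ is a positive constant, independent of $\eps$, times that of $y_j$. By orthogonality, $\|y_j\|_\eps\to0$ for $j\ge2$.

Now $\Lambda y_0=0$ and $\Lambda L_\eps y_1=(m+1)y_1$. Taking $a'=L_\eps^ma$ in \eqref{formula}, and using orthogonality again, we find
\[-S(\phi,L_\eps^ma)=(m+1)\,(m+1)!\,\|y_1\|_\eps^2+o(1)=m!\,\|\Lambda y\|_\eps^2+o(1).\]
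Letting $\eps\to0$ proves the inequality.

If equality holds, then $\|\Lambda y\|_\eps\to0$. Let $a'\in P_0\cap\gamma\rho C_1$. By Proposition \ref{strict}, $a'\in\partial P_0$. So $\|G^{1/2}a'\|_\eps$ is bounded, by \eqref{green} and Lemma \ref{norms}. The right side of \eqref{formula} therefore tends to zero, while the left side does not depend on $\eps$.
\end{proof}

\section{Proof of the main theorem}\label{end}

We prove Theorem \ref{main}. Put $m=d-2n$ and $I=(-1)^nq(\alpha,L^m\alpha)$. If $\alpha$ is numerically trivial, then $I=0$ by definition. We must show that $I\ge0$, and that $I=0$ forces every number $c(\alpha,L^j\beta)$ to vanish.

Replace $\OO$ by the completion of its maximal unramified extension. Each of these numbers is the sum of the corresponding numbers on the irreducible components of $X$, with positive multiplicities. Primitivity passes to the components. So we may assume that $X$ is integral. By \cite[Theorems 4.1 and 6.5]{dJ} there is a projective alteration $g\colon X'\to X$ of one of two kinds.
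\begin{enumerate}
\item[(a)] If $X$ is a $k$-scheme, then $X'$ is a variety.
\item[(b)] If $X$ is flat, then $X'$ is strictly semistable over a finite extension of $\OO$.
\end{enumerate}
By the projection formula, pulling back to $X'$ multiplies all our numbers by $\deg g$. They become intersection numbers of algebraic cycles on varieties, so we may compute them in $H_\infty$. The class $L$ is nef on $X'$. Fix an ample class $A$ on $X'$.

By Proposition \ref{betti}, $H_\infty(M)$ has a basis $(v_t)$ which is orthonormal for $q(x,\sigma y)$. Write the pull-back of $\cl(\alpha)$ as $\sum a_t\otimes v_t$. Here $a_t\in H^{2n}_\infty(X')$ in case (a), and $a_t\in C_1$ in case (b). The $a_t$ are moderate by Proposition \ref{chern}. They are killed by $L^{m+1}$, by primitivity and Theorem \ref{Hinfty}(1). In the same way, the coordinates $a'$ of the pull-back of $L^j\cl(\beta)$ lie in $P_0$.

In case (a), since $\sigma$ fixes algebraic classes,
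\[\deg g\cdot I=\sum_tS(a_t,L^ma_t),\]
and $c(\alpha,L^j\beta)$ is a linear combination of the numbers $S(a_t,a')$. Proposition \ref{smoothcase} gives the result.

In case (b), write $g^*\alpha\cap[X'\times\cW]$ as a sum of cycles $\Phi_i$ on the varieties $D_i\times\cW_k$. Applying $1\otimes e$ to their classes gives an element $\sum\phi_t\otimes v_t$, where $\phi_t\in C_1$ has degree $2n-2$ and weight $-m-1$. Bivariant classes commute with intersection by Cartier divisors, and $\sum[D_i]=0$. So the restriction of $g^*\alpha$ to $D_h\times\cW_k$ is
\[\sum_iD_h\cdot\Phi_i=\sum_{i\ne h}\gamma_i\bigl(\rho_h\Phi_i-\rho_i\Phi_h\bigr).\]
In other words, $a_t=-\gamma\rho\phi_t$. The same computation for $\beta$ shows that $a'\in\gamma\rho C_1$. The sign in the definition of $S$ is $(-1)^{n-1}$ in degree $2n-2$. Hence
\[\deg g\cdot I=-\sum_tS(\phi_t,L^ma_t),\]
and $c(\alpha,L^j\beta)$ is a linear combination of the numbers $S(\phi_t,a')$. Proposition \ref{flatcase} gives the result.\qed

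\begin{thebibliography}{Mil26}

\bibitem[Agu]{Agu} T. Agugliaro, \emph{Standard conjecture of Hodge type for powers of abelian varieties}, arXiv:2510.21562.

\bibitem[Anc]{Anc} G. Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. 223 (2021), 149--212.

\bibitem[AM]{AM} G. Ancona and A. Marmora, \emph{The Hilbert symbol in the Hodge standard conjecture}, arXiv:2210.14001.

\bibitem[And]{And} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996), 5--49.

\bibitem[BG]{BG} S. Bloch and D. Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971), 112--117.

\bibitem[BGS]{BGS} S. Bloch, H. Gillet and C. Soul\'e, \emph{Algebraic cycles on degenerate fibers}, in Arithmetic geometry (Cortona, 1994), Cambridge Univ. Press, 1997.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

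\bibitem[CK]{CK} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982), 101--115.

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986), 457--535.

\bibitem[dCM]{dCM} M. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 693--750.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[De68]{De68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968), 107--126.

\bibitem[De80]{De80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[DR]{DR} S. Doplicher and J. E. Roberts, \emph{A new duality theory for compact groups}, Invent. Math. 98 (1989), 157--218.

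\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{Arithmetic analogs of the standard conjectures}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994.

\bibitem[Gro]{Gro} A. Grothendieck, \emph{Standard conjectures on algebraic cycles}, in Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969, 193--199.

\bibitem[GNA]{GNA} F. Guill\'en and V. Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990), 133--155.

\bibitem[IIK]{IIK} K. Ito, T. Ito and T. Koshikawa, \emph{The Hodge standard conjecture for self-products of K3 surfaces}, arXiv:2206.10086.

\bibitem[KM]{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974), 73--77.

\bibitem[Kle]{Kle} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

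\bibitem[K\"un]{Kun} K. K\"unnemann, \emph{The K\"ahler identity for bigraded Hodge--Lefschetz modules and its application in non-archimedean Arakelov geometry}, J. Algebraic Geom. 7 (1998), 651--672.

\bibitem[McM]{McM} P. McMullen, \emph{On simple polytopes}, Invent. Math. 113 (1993), 419--444.

\bibitem[Mil02]{Mil02} J. S. Milne, \emph{Polarizations and Grothendieck's standard conjectures}, Ann. of Math. 155 (2002), 599--610.

\bibitem[Mil26]{Mil26} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.

\bibitem[OAI]{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, github.com/openai/math.

\bibitem[Sai]{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988), 849--995.

\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic geometry}, Proceedings of the ICM (Rio de Janeiro, 2018), Vol. I.

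\bibitem[Ste]{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\end{thebibliography}
\end{document}
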